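\documentclass[reqno]{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{{\bf R}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Exotic smoothings and scalar curvature at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our aim is to show that the topology of an open $4$-manifold never guarantees a complete metric of uniformly positive scalar curvature. Chodosh, Maximo and Mukherjee \cite{CMM} found exotic $\R^4$'s with no such metric, and proved that every \emph{tame} noncompact $4$-manifold has a smoothing with no such metric. This leaves the manifolds of infinite topological type. Many of these do carry such metrics in their usual smoothings, for example infinite connected sums of copies of $S^2\times S^2$ and $S^1\times S^3$. We settle the general case, with no hypothesis on the ends, the homology, the fundamental group or the orientability. The conclusion holds at each end separately.

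\begin{thm}\label{main}
Every connected noncompact topological $4$-manifold without boundary has a smooth structure with the following property. For every complete Riemannian metric and every end $e$,
$$\liminf_{x\to e}\; r(x)^2\, s(x)\;\leq\; 12\pi^2 ,$$
where $s$ is the scalar curvature and $r$ is the distance from a base point. In particular, no complete metric has uniformly positive scalar curvature on a neighborhood of any end.
\end{thm}

We need three known results. The first is Gromov's band inequality.

\begin{thm}[\cite{Gr}, \cite{R}]\label{band}
Let $A$ be a compact connected oriented Riemannian $4$-manifold whose boundary components are divided into two nonempty sets. Suppose that $s\geq\sigma>0$ and that the distance between the two sets exceeds $\pi\sqrt{3/\sigma}$. Then they are separated by a closed hypersurface which admits a metric of positive scalar curvature.
\end{thm}

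The second, due to Eliashberg and to Lisca and Mati\'c, places certain handlebodies inside closed manifolds. Our Stein domains are compact and may be disconnected.

\begin{thm}[\cite{E}, \cite{G1}, \cite{LM}]\label{stein}
{\rm (a)} A Stein domain remains Stein after adding $0$-handles, orientable $1$-handles, and $2$-handles along Legendrian knots with framing $tb-1$.

{\rm (b)} A connected Stein domain embeds smoothly in a closed K\"ahler surface with $b^+>1$, preserving orientation, so that the K\"ahler form is exact on it.
\end{thm}

The third concerns Seiberg--Witten invariants. For a closed connected oriented $M$ with $b^+>1$ and a class $\varpi\in H^2(M;\R)$, put
$$\SW_\varpi(M)=\sum_{\mathfrak s}\SW(M,\mathfrak s)\,t^{\,c_1(\mathfrak s)\cdot\varpi}.$$
This is defined up to sign and lies in the integral domain ${\bf Z}[\R]$. For disconnected $M$ we multiply over the components. The \emph{sum} along disjoint oriented framed tori $T,T'$ is formed by removing their tubular neighborhoods and gluing the two new boundaries. The gluing map is the product of an orientation preserving map $T\to T'$ and a reflection of the normal circle.

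\begin{thm}\label{sw}
{\rm (a) (\cite{T1}, \cite{T2})} If $(M,\omega)$ is symplectic with $b^+>1$, then among the spin$^c$ structures with nonzero invariant exactly one maximizes $c_1\cdot[\omega]$, and its invariant is $\pm1$. If the canonical class is zero, then $\SW_\varpi(M)=\pm1$ for all $\varpi$.

{\rm (b) (\cite{T3})} Let $M'$ be obtained from $M$ by a sum along $T,T'$, where $\varpi(T)=\varpi(T')=a\neq0$ and all components of $M$ and $M'$ have $b^+>1$. For every class $\varpi'$ on $M'$ that agrees with $\varpi$ on the complement of the tori,
$$\SW_{\varpi'}(M')=\pm(t^a-t^{-a})^2\,\SW_\varpi(M).$$

{\rm (c) (\cite[\S3.11]{KM})} If a connected $3$-manifold admitting positive scalar curvature divides $M$ into two pieces with $b^+>0$, then $\SW_\varpi(M)=0$ for all $\varpi$.
\end{thm}

In (b), a class $\varpi'$ exists by the Mayer--Vietoris sequence. The formula results from applying Taubes' gluing theorem to both $M$ and $M'$, each $T^2\times D^2$ contributing the factor $\pm(t^a-t^{-a})^{-1}$.

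Two things prevent a direct use of Theorem \ref{stein}. An open $4$-manifold may need infinitely many $3$-handles. Also, when it is nonorientable, every piece of it appears in the double cover with both orientations. After some preliminaries we deal with both difficulties at once, by trading each $3$-handle for Stein handles and two sums along tori.

\section{Definitions}

We write $\wh D$ for the orientation double cover of a $4$-manifold $D$, with its tautological orientation. If $D$ is oriented, $\wh D=D\sqcup -D$. A subset with an orientable neighborhood has two disjoint lifts, and their neighborhoods are oppositely oriented.

\smallskip
\emph{Convex surfaces} (\cite{Gi}, \cite{H}). Let $S$ be a closed oriented surface in a contact $3$-manifold, and let $\beta$ be the restriction of a contact form to $S$. The surface is convex if there is a function $u$ with
$$u\,d\beta+\beta\wedge du>0 .$$
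This can be arranged by a small isotopy, and it is unaffected when $\beta$ and $u$ are multiplied by the same positive function. The dividing set $\Gamma=\{u=0\}$ is nonempty, and the Euler class of the contact structure evaluates on $S$ to $\chi(\{u>0\})-\chi(\{u<0\})$.

A graph in $S-\Gamma$ is \emph{nonisolating} if every component of its complement meets $\Gamma$. By the Legendrian realization principle (\cite{H}, \cite{HKM}), such a graph becomes Legendrian after an isotopy of $S$ in a product neighborhood. Its ribbon, a thin surface tangent to the contact planes along it, is then isotopic to its regular neighborhood in $S$. The contact orientation of the ribbon agrees with the orientation of $S$ exactly when $u>0$ on the graph.

Suppose that two disjoint Legendrian graphs in the boundary of a Stein domain have ribbons $P,P'$, identified by an orientation preserving diffeomorphism which matches the graphs. Attach $P\times[-1,1]\times I$ along $P\times[-1,1]$ and $P'\times[-1,1]$ so that the result is oriented. This amounts to attaching handles as in Theorem \ref{stein}(a), so the result is Stein \cite{Av}.

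\smallskip
\emph{Casson handles} (\cite{F}, \cite{G1}, \cite{G2}). A kinky handle with enough positive double points can be attached to any framed knot in the boundary of a Stein domain so that the Stein structure extends. It consists of $1$- and $2$-handles. Repeating this builds finite towers, and in the limit a Casson handle. Any two Casson handles have a common refinement, which embeds smoothly in both relative to the attaching region. By Freedman's theorem, every Casson handle is homeomorphic to an open $2$-handle relative to the attaching region.

\smallskip
\emph{Genus handles.} Let $F$ be an oriented surface of genus $g$ with one boundary circle. A \emph{genus $g$ handle} is a copy of $F\times D^2$ attached along a framed knot. It embeds in the $2$-handle with the same attaching map, by adding trivial tubes to the core.

Conversely, let $a_1,\dots,a_g\subset F$ be disjoint curves with connected planar complement, and surger $F\times D^2$ along the circles $a_i\times0$ with their product framings. The rotation of $D^2$ extends over the result. Its fixed set is the disc obtained by compressing $F$, and each slice $F\times(\text{radius})$ becomes a compression body. So the result contains a $2$-handle with the original framing, and the surfaces $F\times\{\theta\}$, $\theta\in\partial D^2$, are joined to parallel copies of its core by disjoint compression bodies.

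\begin{lem}\label{genus}
Let a $2$-handle be attached to a Stein domain $E$ with any framing, and fix an extension of the spin$^c$ structure of $E$ over it. For all large $g$, the union of $E$ with the corresponding genus $g$ handle has a Stein structure inducing this spin$^c$ structure.
\end{lem}

\begin{proof}
Make the attaching circle a Legendrian knot $K$, and let $f$ be the framing. Let $k$ be the first Chern number of the given extension relative to the tangent field of $K$. The core of the genus handle is homologous to the core of the $2$-handle, so $k$ does not depend on $g$.

Attaching the cotangent disc bundle of $F$ along a Legendrian knot extends the Stein structure, with framing $tb+2g-1$ and relative Chern number $0$. In the diagrams of \cite{G1}, this is the connected sum of the knot with $g$ copies of the attaching circle of $T^2\times D^2$. To get the framing $f$ we first stabilize $K$ exactly $z=tb(K)+2g-1-f$ times. The choices of stabilizations give extensions with Chern numbers $-z,-z+2,\dots,z$ relative to the tangent field of $K$. An extension is determined by this number, and the numbers of all extensions have the same parity. So the required extension occurs once $z\geq|k|$.
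\end{proof}

\emph{Trivial surgeries.} A null-homotopic circle in a $4$-manifold is isotopic to a small unknotted circle. Surgery on it is therefore a connected sum with an $S^2$-bundle over $S^2$, whose type is determined by the framing and the null-homotopy. If the circle is joined to the boundary by an arc, this connected sum is the same as attaching two $2$-handles along a small Hopf link at the end of the arc. Nothing is moved outside a neighborhood of the null-homotopy and the arc. The same holds for infinitely many circles when the null-homotopies and arcs form a locally finite family. To see this, make the immersed discs disjoint and embedded by pushing their double points off their boundaries.

\section{Applications}

\subsection{}
We first make a surface cobordant to a pair of tori, using handles that are Stein for both orientations.

\begin{prop}\label{fold}
Let $D$ be a compact $4$-manifold and $S\subset\partial D$ a closed connected oriented two-sided surface. Let $E$ be a Stein domain obtained from $\wh D$ by attaching handles away from the two lifts of $S$, and suppose that $c_1(E)$ vanishes on both lifts.

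Then one can attach $1$- and $2$-handles to $D$ in an arbitrarily small neighborhood of $S$, obtaining $D'$, so that $E$ together with the lifted handles is Stein, with spin$^c$ structure extending that of $E$. Moreover, the interior of $D'$ contains a compact connected oriented two-sided $3$-manifold $V$ with the following properties.
\begin{enumerate}
\item $V$ lies in the union of the new handles and a collar of $\partial D$ near $S$. Its boundary consists of the copy of $S$ at the inner end of the collar and two tori $T_1,T_2$.
\item $V$ contains $S^1\times\Pi$, with $\Pi$ a pair of pants, having $T_1,T_2$ as two of its boundary components.
\item A properly embedded disc in the new handles meets $T_1$ and $T_2$ once each, with opposite signs.
\item Every loop in $V$, pushed to the positive side, is freely homotopic into $\partial D'$ by a homotopy near $V$ which stays on that side.
\end{enumerate}
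\end{prop}

\begin{proof}
Make both lifts convex by isotoping the Stein structure. This gives two dividing sets $\Gamma_1,\Gamma_2\subset S$, and a pair of signs on each region of $S-(\Gamma_1\cup\Gamma_2)$. The lifts are disjoint, so $\Gamma_1$ and $\Gamma_2$ can be isotoped independently. Arrange that they are transverse and that every component of each meets the other.

\emph{Step 1: making the dividing sets disjoint.} Since $\Gamma_1$ bounds, the crossings can be grouped into pairs of opposite sign. At the two crossings of a pair, the four pairs of signs occur in opposite cyclic orders. Attach an orientable $1$-handle to $D$ with its feet at these two points, and tube $S$ over it. The tubed surface is oriented. The two dividing sets continue along the tube as four parallel arcs, joining each quadrant to the quadrant with the same signs.

We check, for one lift at a time, that this describes the dividing set after a Stein handle attachment. Near a point of $\Gamma_i$ we can rescale $(\beta,u)$ and choose coordinates $p,x$ on $S$ with $(\beta,u)=(\pm dp,x)$. The form $\beta$ determines the germ of the contact structure \cite{Gi}. We may therefore use the standard model
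$$\lambda=2p\,dq+q\,dp+\tfrac12(x\,dy-y\,dx)$$
for the handle. Here the old manifold is $\{|q|\geq1\}$, the handle is $\{p^2+x^2+y^2\leq h(q^2)\}$ with $h$ positive and increasing, corners are rounded, and the tubed surface is the part of the new boundary where $y=0$. On this surface $\beta=2p\,dq+q\,dp$. Taking $u=x$ gives
$$u\,d\beta+\beta\wedge du=\iota_\zeta(dp\wedge dq\wedge dx),\qquad \zeta=2p\,\partial_p-q\,\partial_q+x\,\partial_x .$$
This form vanishes nowhere, since $\zeta$ is transverse to the surface. So the surface is convex, and its dividing set runs along the tube in two arcs, with regions of equal sign joined. These arcs agree with the prescribed ones up to Dehn twists about the tube. Such twists extend over the $1$-handle by rotating its cocore, and can be removed by pulling back the Stein structure.

Let $S'$ be the result of all the tubings. Now $\Gamma_1$ and $\Gamma_2$ are disjoint. Each of their components runs along a tube, so \emph{every region of $S'-(\Gamma_1\cup\Gamma_2)$ is adjacent to both $\Gamma_1$ and $\Gamma_2$}.

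\emph{Step 2: pairing the pants.} By the last property there is a function $f:S'\to[1,2]$ with $f^{-1}(i)=\Gamma_i$ whose critical points in the regions are saddles with distinct values. Each saddle lies on a figure eight in its level set, whose regular neighborhood is a pair of pants. The complement of these pants consists of annuli.

Let $n_{\pm\pm}$ count the pants with given signs. Each of these numbers is minus the Euler characteristic of the union of the corresponding regions. Since $c_1$ vanishes on both lifts of $S'$,
$$n_{++}+n_{+-}=n_{-+}+n_{--},\qquad n_{++}+n_{-+}=n_{+-}+n_{--}.$$
Hence $n_{++}=n_{--}$ and $n_{+-}=n_{-+}$. So we can group the pants into pairs $P,P'$ in which \emph{both} signs are opposite.

For each pair, choose a diffeomorphism $P\to P'$ which matches the figure eights and reverses the orientation of $S'$. Attach $P\times[-1,1]\times I$ along thin bicollars of $P$ and $P'$, matching the normal coordinates. Consider the union of the collar on $S$, the solid tubes of Step 1, and the cores $P\times0\times I$. It is a connected oriented two-sided $3$-manifold. Apart from the inner copy of $S$, its boundary is a union of annuli, and so consists of tori.

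Next we make attachments of the same kind along pairs of thin annuli around regular level circles of $f$, disjoint from the pants. If the two annuli lie on different boundary tori, those tori merge. Continue until one torus remains. Finally, in an annulus $S^1\times[0,3]$ of $S'$ lying on this torus, pair $S^1\times[0,1]$ with $S^1\times[2,3]$ by $(\theta,w)\mapsto(\theta,3-w)$. This splits the torus into two tori $T_1,T_2$. Remove a thin collar of these tori, so that they lie in the interior, and call the resulting $3$-manifold $V$.

Property (1) is clear. The last attachment gives (2), and the disc $\{\theta\}\times[0,1]\times[-1,1]\times\{\frac12\}$ in it gives (3). For (4), homotope a loop in $V$ to a union of arcs in $S'$ and arcs $\{z\}\times0\times I$ in the attached pieces. Then increase the normal coordinate. The first arcs move to a parallel copy of $S'$ beyond the attaching regions. The second move to the faces with normal coordinate $1$, and the connecting segments also end up in $\partial D'$.

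\emph{Step 3: the attachments are Stein.} Fix $i\in\{1,2\}$ and let $\gamma$ be one of the figure eights or level circles used above. From any point outside $\gamma$ we can reach $\Gamma_1\cup\Gamma_2$ without meeting $\gamma$, by moving monotonically away from the level of $\gamma$. If we arrive at the dividing set other than $\Gamma_i$, we cross it. The adjacent region is different from the one we left, so at least one of the two misses $\gamma$, and that one leads to $\Gamma_i$. Thus $\gamma$ is nonisolating for $\Gamma_i$.

In the $i$-th lift, realize these graphs as Legendrian graphs on distinct parallel copies of $S'$. The union of their ribbons is isotopic to the union of our pants and annuli. Paired pants have opposite $i$-th signs, so their identification preserves the contact orientations. For annuli there is no condition, since a half turn about the core reverses the orientation of an annulus. Hence in each lift all the attachments are attachments along ribbons, and they preserve the Stein condition.
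\end{proof}

\subsection{}
The obstruction to positive scalar curvature will come from the following torus. In $T^3=\R^3/{\bf Z}^3$ take the circles
$$\ell_x=\{y=\tfrac12,\ z=\tfrac13\},\qquad \ell_y=\{x=\tfrac12,\ z=-\tfrac13\},\qquad \ell_z=\{x=y=0\}.$$
Let $\mu$ be the meridian of $\ell_z$. Let $Y$ be the result of $+1$ surgery on $\ell_z$, and let $c\subset Y$ be the core of the surgery. Then $Y$ is a circle bundle over $T^2$ with Euler number $\pm1$. So $Q=S^1\times Y$ is the Kodaira--Thurston manifold, which is symplectic with zero canonical class and $b^+=2$.

Put $T=S^1\times c$. By \emph{the surgery on $T$} we mean the regluing which makes $\mu$ bound a disc again. It turns $Q$ into $T^4$. The tori $S^1\times\ell_x$ and $S^1\times\ell_y$ are independent in the real homology of both $Q$ and $T^4$. Let $O$ be the sum of $Q$ with two copies of $T^2\times D^2$, formed along these two tori and the two cores $T^2\times 0$. Thus $O$ is diffeomorphic to the exterior of the two tori in $Q$.

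\begin{lem}\label{ball}
After $2$-handles are attached to $O$ along a suitable framed link, $T$ lies in the interior of a smooth $4$-ball which the surgery on $T$ turns into a manifold with $b^+>0$.
\end{lem}

\begin{proof}
The curve $\mu$ is a longitude of $c$, and it bounds the punctured torus $F$ at height $z=0$. So $T$ bounds $S^1\times F$. The three generators of $\pi_1(S^1\times F)$ slide vertically into $\partial O$ without meeting $T$. Attach $2$-handles along generators of the fundamental groups of both components of $\partial O$. Then every loop in the interior of $S^1\times F$ is null-homotopic in the complement of $T$.

Surgery on some framed link turns $S^1\times F$ into $S^1\times D^2$ relative to the boundary. Perform the same surgeries on the $4$-manifold. They are trivial surgeries in the complement of $T$, so they amount to attaching further $2$-handles. Now $T$ bounds a solid torus with meridian $\mu$ and null-homotopic core. This solid torus lies in a ball. After the surgery on $T$, its meridian disc closes up to a sphere meeting the new core torus once. That torus has square zero, so $b^+>0$.
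\end{proof}

\subsection{}
We can now construct the smoothings.

\begin{thm}\label{embed}
Let $X$ be a connected noncompact topological $4$-manifold without boundary. There is a smoothing of $X$, and a locally finite family of disjoint topological balls $B_v\subset X$, such that every neighborhood of every end contains some $B_v$. The interior of each $B_v$ contains a smooth torus $T_v$ with a specified surgery, and the following hold.
\begin{enumerate}
\item[(a)] The surgery turns $B_v$ into a manifold with $b^+>0$.
\item[(b)] Let $\Omega\subset\wh X$ be a compact codimension zero submanifold whose interior contains a lift of some $T_v$, and let $\Omega'$ be the result of the surgery on that lift. Then $\Omega'$ embeds smoothly, preserving orientation, in a closed connected $M$ with $b^+(M-\Omega')\geq2$ and $\SW_\varpi(M)\neq0$ for some $\varpi$.
\end{enumerate}
\end{thm}

\begin{proof}
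Begin with any smoothing of $X$ \cite{Q} and a smooth triangulation. A regular neighborhood $H$ of the $3$-skeleton is a locally finite handlebody without $4$-handles, in which every $2$-handle meets some $3$-handle. Its complement consists of one ball in each $4$-simplex. Join these balls to infinity by a locally finite family of disjoint proper rays missing the $0$-handles. Removing the balls and the rays does not change the diffeomorphism type of $X$. So $X$ embeds in the interior of $H$ by a map which is the identity near the centers of the $0$-handles. Fix a spin$^c$ structure $\mathfrak s$ on $\wh X$; every oriented $4$-manifold, compact or not, has one \cite[\S5.7]{GS}.

\emph{Step 1: the induction.} Number the handles of $H$ so that each follows the handles of lower index which it meets. We construct increasing compact manifolds $G_n\subset D_n$, framed links $\Lambda_n\subset\partial D_n$, and Stein domains $E_n$, with these properties.
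\begin{itemize}
\item $G_n\subset H$ is made from those of the first $n$ handles which have index at most $2$, with each $2$-handle replaced by a genus handle inside it.
\item $E_n$ is obtained from $\wh D_n$ by attaching a finite tower of kinky handles along each lift of each component of $\Lambda_n$.
\item The spin$^c$ structure of $E_n$ is isomorphic to $\mathfrak s$ over $\wh G_n$.
\end{itemize}
At the same time we specify some sums along tori in the interior of $D_n$. These are not performed in $E_n$.

For a $0$-handle $v$, add it together with two copies of $T^2\times D^2$. Join one of these to it by a $1$-handle whose foot lies in $\partial H$. Specify the sums of their cores with a copy of $Q$. These sums produce a copy $O_v$ of $O$, containing a copy $T_v$ of $T$. Add the link of Lemma \ref{ball} to $\Lambda_n$.

For a $1$-handle, attach it. The isomorphism of spin$^c$ structures extends over its lifts.

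For a $2$-handle, apply Lemma \ref{genus} to its two lifts, with the extensions given by $\mathfrak s$. Attach a genus handle whose genus is large enough for both.

For a $3$-handle $j$, replace the parallel copies of cores in its attaching sphere by the corresponding surfaces $F\times\{\theta\}$. This gives a closed connected orientable two-sided surface $S_j$ in the boundary. Its lifts are null-homologous in $\wh X$, so $c_1$ vanishes on them. Apply Proposition \ref{fold}, obtaining new handles and a $3$-manifold $V_j$ with tori $T_1,T_2$. Also add a separate copy of $T^2\times D^2$. We specify two sums.
\begin{itemize}
\item[(i)] Sum $T_1$ with $-T_2$, using the framings given by $V_j$ and a map which is the identity on the first factor of $S^1\times\Pi$. This closes $V_j$ up to an oriented two-sided $3$-manifold $W_j$ whose boundary is the inner copy of $S_j$. It closes $\Pi$ up to a punctured torus.
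\item[(ii)] Let $\tau$ be a simple closed curve in that punctured torus which crosses the glued circle once. Let $L_j$ be the torus $S^1\times\tau$, pushed to the negative side of $W_j$. Sum $L_j$ with the core of the new $T^2\times D^2$.
\end{itemize}
The group $\pi_1(W_j)$ is generated by $\pi_1(V_j)$ and $\tau$. After these sums, a finite set of generators of $\pi_1(V_j)$ is freely homotopic into the boundary by Proposition \ref{fold}(4). The loop $\tau$ is freely homotopic into the boundary of the new $T^2\times D^2$. Add the resulting boundary curves to $\Lambda_n$, with any framings. Once $2$-handles are attached along them, every loop in $W_j$ is null-homotopic in a small neighborhood of $W_j$, these homotopies and these handles. Also add, near $S_j$, the finitely many Hopf links called for in Step 2. They are determined by choices that can be made at this stage.

After treating each handle of $H$, add one more stage to every tower, keeping the Stein condition. The neighborhoods of the surfaces $S_j$ are taken disjoint from each other and from the attaching regions of all later handles, so the induction can continue.

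Let $G$, $D$ and $\Lambda$ be the unions over $n$; they are locally finite. Let $N$ be the result of all the specified sums, so that $\partial N=\partial D$. Let $Z_0$ be the interior of $N$ with $2$-handles attached along $\Lambda$.

\emph{Step 2: $H$ embeds smoothly in $Z_0$.} Let $N_1$ be $N$ with these $2$-handles attached, except those along the Hopf links belonging to the $3$-handles. It contains a copy of $G$, obtained by deleting a collar. The $W_j$ are disjoint and meet this copy exactly in their boundaries.

Surger $N_1$ along the circles $a_i\times0$ in all the genus handles of this copy. As explained in Section 2, the result contains the union of the handles of $H$ of index at most $2$. The $j$-th attaching sphere now bounds a $3$-manifold $W_j^+$, which is $W_j$ with compression bodies added. The $W_j^+$ are disjoint, orientable and two-sided, and $\pi_1(W_j)\to\pi_1(W_j^+)$ is onto. Choose a framed link in each $W_j^+$ whose surgery is a $3$-ball, and perform the same surgeries on the $4$-manifold. The resulting balls are cores for the $3$-handles, so the surgered manifold contains $H$.

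Each circle $a_i\times0$ is homotopic within its genus handle into some $S_j$; assign it to the first such $j$. Thus all the circles just used are null-homotopic, with finitely many for each $j$, and their null-homotopies form a locally finite family. By general position, the null-homotopies for the second collection of circles miss the first collection. So these are trivial surgeries, and we take their Hopf links to be the ones left unspecified in Step 1. This embeds $H$ in $Z_0$.

Nothing has been moved near the pieces $O_v$ or the $1$-handles leading to them. So we may stretch each $0$-handle $v$ along an arc until the part of it near its center contains the ball given by Lemma \ref{ball}. We get a smooth open embedding of $X$ in $Z_0$, and we let $B_v\subset X$ be the preimage of that ball. There is one such ball near each vertex of the triangulation, so every neighborhood of an end contains some $B_v$.

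\emph{Step 3: the new smoothing.} The towers on the two lifts of a component of $\Lambda$ grow into two Casson handles. Attach a common refinement of these to $N$ along that component, and let $Z$ be the interior of the resulting manifold. By Freedman's theorem there is a homeomorphism $Z_0\to Z$ which is the identity on the interior of $N$. Give $X$ the smooth structure pulled back from $Z$. The tori $T_v$ lie in $N$, so they are still smooth. Property (a) holds by Lemma \ref{ball}.

\emph{Step 4: closing up.} A refinement embeds in both of the Casson handles it refines. Hence, for $n$ large, $\Omega$ embeds smoothly in the manifold obtained from $E_n$ and finitely many copies of $\pm Q$ by performing the lifts of the specified sums. Reflection of the $S^1$ factor identifies $-Q$ with $Q$. To embed $\Omega'$ instead, we replace one copy of $Q$ by $T^4$.

Join the components of $E_n$ by $1$-handles. Attach $2$-handles along two split Legendrian knots with $tb=2$ in a small ball. They carry two disjoint surfaces of square $1$, which we may take disjoint from the image of $\Omega$ and from all our tori. Then attach Legendrian $2$-handles along curves of infinite order in the homology of the boundary, until the boundary is a rational homology sphere. Call this Stein domain $E$, and embed it in a K\"ahler surface $(M_0,\omega)$ by Theorem \ref{stein}(b).

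Both restriction maps
$$H^2(M_0;\R)\to H^2(E;\R)\to H^2(\wh D_n;\R)$$
are onto. For the first this is because $\partial E$ is a rational homology sphere, and for the second because only $1$- and $2$-handles were attached. Choose $\eta\in H^2(M_0;\R)$ whose restriction to $\wh D_n$ is dual to the sum of the lifted discs of Proposition \ref{fold}(3) and the discs $\{\mathrm{pt}\}\times D^2$ in the copies of $T^2\times D^2$. With suitable orientations, $\eta$ has the value $1$ on every lift of $T_1$, of $-T_2$, and of a core $T^2\times0$.

Put $\varpi=[\omega]+\epsilon\eta$. Since $\omega$ is exact on $E$, the class $\varpi$ has the value $\epsilon$ on all these tori. Only finitely many spin$^c$ structures have nonzero invariant, so for small $\epsilon>0$ Theorem \ref{sw}(a) shows that the leading coefficient of $\SW_\varpi(M_0)$ is $\pm1$. On each copy of $Q$, and on $T^4$, choose $\varpi$ with the value $\epsilon$ on $S^1\times\ell_x$ and $S^1\times\ell_y$. These components have $\SW_\varpi=\pm1$.

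Now perform the sums one at a time. After a sum of type (i), write $T_1=S^1\times\ell$. In the $3$-torus along which we glued, the product of $\ell$ with the normal circle is a torus meeting $L_j$ once. Its dual class vanishes on the complement of that $3$-torus. Adding a multiple of this class to $\varpi'$, we arrange $\varpi'(L_j)=\epsilon$. Thus every sum is formed along two tori on which the current class has the value $\epsilon$.

The component coming from $M_0$ always contains the two surfaces of square $1$, so it has $b^+>1$. By Theorem \ref{sw}(b), each sum multiplies the invariant by $\pm(t^\epsilon-t^{-\epsilon})^2$. The final manifold $M$ therefore satisfies (b).
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{main}]
Give $X$ the smoothing of Theorem \ref{embed}. Suppose that a complete metric satisfies $r^2s\geq C>12\pi^2$ on a neighborhood $U$ of some end. We may take $U$ to be a component of the complement of a compact set. Lift the metric and the function $r$ to $\wh X$, and let $\wh U$ be the preimage of $U$.

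For large $\rho$, the set $\wh U\cap\{\rho\leq r\leq2\rho\}$ is compact, and on it $s\geq\sigma=C/4\rho^2$. Moreover
$$\pi\sqrt{3/\sigma}=\rho\sqrt{12\pi^2/C}<\rho .$$
Approximate $r$ by a smooth function and take regular values close to $\rho$ and $2\rho$. We get a compact submanifold of this set whose inner and outer boundaries are more than $\pi\sqrt{3/\sigma}$ apart. Apply Theorem \ref{band} to each component which meets both boundaries. This gives a closed hypersurface $Y_\rho$, admitting positive scalar curvature, which separates $\wh U\cap\{r\leq\rho\}$ from $\wh U\cap\{r\geq2\rho\}$.

Choose $B_v\subset U\cap\{r>2\rho\}$, and choose $\rho'$ greater than the maximum of $r$ on $B_v$. Remove thin tubular neighborhoods of $Y_\rho$ and $Y_{\rho'}$ from $\wh X$, and let $\Omega$ be the component containing a lift of $B_v$. It is compact, and its boundary admits positive scalar curvature. Drill out arcs joining its boundary components, away from the lift of $B_v$. The boundary is now connected. It still admits positive scalar curvature, because this property is preserved by connected sums \cite{GL}.

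Perform the surgery on the lift of $T_v$, and embed the result $\Omega'$ in $M$ by Theorem \ref{embed}(b). The hypersurface $\partial\Omega'=\partial\Omega$ divides $M$ into two pieces. Both have $b^+>0$, by parts (a) and (b) of that theorem. Theorem \ref{sw}(c) now gives $\SW_\varpi(M)=0$ for all $\varpi$, a contradiction.
\end{proof}

\begin{rem}
In particular, whenever a smooth open $4$-manifold has a complete metric of uniformly positive scalar curvature, it is homeomorphic to one which has no such metric. This applies to every noncompact covering space of a closed $4$-manifold of positive scalar curvature.
\end{rem}

\begin{rem}
The strategy of playing gauge theory against hypersurfaces of positive scalar curvature in an end is that of \cite{CMM}. Using the theorems of Eliashberg and Lisca--Mati\'c together to get smooth information about handlebodies goes back to \cite{LM} and \cite{AM}. Gompf \cite{G1}, \cite{G2} carried this over to open handlebodies without $3$-handles by means of Casson handles. The common refinement used above for nonorientable manifolds is his. Killing loops by sums along tori follows \cite{G3}, and the use of a null-homologous torus whose surgery recovers a symplectic manifold follows \cite{FPS}. What is added here is the treatment of $3$-handles, by Proposition \ref{fold} and the sums (i) and (ii).
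\end{rem}

\begin{rem}
We have not tried to optimize the constant $12\pi^2$. The argument needs a lower bound of order $r^{-2}$, and it does not decide whether these smoothings admit complete metrics whose scalar curvature is merely positive.
\end{rem}

\end{document}
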